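\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\CC{\mathbb C}\def\PP{\mathbb P}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}
\def\Af{\mathbb A}\def\Gm{\mathbb G_m}\def\TT{\mathbb T}
\def\Bc{\mathcal B}\def\Dc{\mathcal D}\def\Ec{\mathcal E}\def\Fc{\mathcal F}
\def\Gc{\mathcal G}\def\Kc{\mathcal K}\def\Oc{\mathcal O}\def\Qc{\mathcal Q}
\def\Tc{\mathcal T}\def\Xc{\mathcal X}\def\Yc{\mathcal Y}
\def\ii{\mathrm i}\def\bt{\mathbf t}\def\wt{\widetilde}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Sym}{Sym}
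\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title{Normal crossing $K$-equivalence, multiple roofs and mutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A simple $K$-equivalence is resolved on each side by the blowup of a smooth subvariety. We allow the centers to be transversal unions of $k$ smooth subvarieties, so that the roof is replaced by a flag variety with $2k$ projective bundle structures. We prove that every homogeneous $K$-equivalence of this kind gives a derived equivalence, for all semisimple groups and all $k$. This includes flops between smooth varieties for which every intermediate model is singular. For $k=1$, combined with work of Rampazzo and Zhang, it proves the $DK$-conjecture for all simple $K$-equivalences. The mutations are obtained by analytic continuation along the spectrum of the Toda lattice.
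\end{abstract}
\maketitle

\section{Introduction}

The $DK$-conjecture \cite{BO,Kaw} predicts that $K$-equivalent smooth projective varieties are derived equivalent. Its first test case is a \emph{simple} $K$-equivalence, which is resolved on each side by one blowup in a smooth center. Kanemitsu \cite{Kan} showed that the exceptional divisor is then a family of \emph{roofs}, that is, Fano varieties of Picard rank two with two $\PP^{r-1}$-bundle structures.

Equivalences for particular roofs were found in \cite{BO,Kaw,Nam,Seg,Ued,Mor,Har,Xie,RX,DHKR}. Our starting point is the theorem of Rampazzo \cite[Theorem 1.1]{Ram}, which proves the conjecture when the exceptional divisor is a roof bundle of type $A_n\times A_n$, $A^M_n$, $A^G_4$, $C_2$ or $G_2$. Recently Rampazzo and Zhang \cite{RZ} classified all roofs and proved the conjecture for simple $K$-equivalences in dimension at most $15$. These arguments exhibit mutations or tilting bundles one type at a time. They do not reach the type $F_4$, or more than the first members of the series $A^G$, $C$ and $D$.

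We remove the restriction on the type, and we no longer require the centers to be smooth. If each center is a transversal union of $k$ smooth subvarieties, the deepest stratum of the exceptional divisor has $2k$ projective bundle structures. In the homogeneous case its fibers are flag varieties of Picard rank $2k$, which we call \emph{multiple roofs} (Definitions \ref{def_roof} and \ref{def_keq}).

\begin{theorem}\label{thm_main}(Theorem \ref{thm_global})
Let $\Xc_+\dashrightarrow\Xc_-$ be a homogeneous normal crossing $K$-equivalence of any type, with any number of exceptional divisors. Then $\Xc_+$ and $\Xc_-$ are derived equivalent.
\end{theorem}

For $k=1$ the results of \cite{RZ} allow us to drop homogeneity.

\begin{theorem}\label{thm_simple}(Corollary \ref{cor_simple})
Smooth projective varieties related by a simple $K$-equivalence are derived equivalent, in every dimension.
\end{theorem}

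In general, Theorem \ref{thm_main} cannot be obtained by applying Theorem \ref{thm_simple} to one divisor at a time.

\begin{theorem}\label{thm_example}(Proposition \ref{prop_example})
For every $k\geq2$ there is a projective variety of dimension $2k(k+1)$ with $2^k$ projective small $\QQ$-factorializations, exactly two of which are smooth. These two have opposite relative nef cones, and they are related by a homogeneous normal crossing $K$-equivalence.
\end{theorem}

For $k\geq 2$ homogeneity remains a hypothesis, since we do not classify normal crossing $K$-equivalences. Our equivalences are not given by explicit kernels.

The proof is guided by the expectation that semiorthogonal components correspond to eigenvalues of quantum multiplication \cite{Dub,KS}. Halpern-Leistner \cite{HL2} proposed this as a route to derived equivalences of birational varieties. For $G/B$ the eigenvalues are governed by the Toda lattice \cite{Kim}. We work directly with the Toda equations and use no Gromov--Witten theory. After adding a $\Gm$-action, we attach exceptional objects to the eigenvalues on a small region of the parameter space, where everything reduces to $\PP^1$. This region is a tube whose convex hull is the whole space, so a Hartogs argument supplies all the remaining mutations.

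\subsection{Organization of the paper}
Section \ref{sec_con} contains the definitions and Section \ref{sec_ex} the example. Section \ref{sec_mut} develops mutations of periodic exceptional collections, and Section \ref{sec_toda} constructs such collections along the Toda spectrum. We prove the equivalence for the local models in Section \ref{sec_local} and globalize it in Section \ref{sec_global}. The computation on $\PP^1$ is in Appendix \ref{app}.

\section{Construction}\label{sec_con}

\subsection{Notation and conventions}
We work over $\CC$. Functors are derived, and categories carry their standard dg enhancements. Let $G$ be a simply connected semisimple group with Borel subgroup $B$, Cartan subalgebra $\mathfrak t$ and Weyl group $W$. The fundamental weights $\omega_\alpha$ have sum $\rho$. We identify weights with line bundles on $G/B$, dominant weights being nef.

\subsection{Multiple roofs}
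\begin{definition}\label{def_roof}
Mark $2k$ distinct nodes $\alpha_1^\pm,\dots,\alpha_k^\pm$ of the Dynkin diagram of $G$, and let $I$ be the set of unmarked nodes. Suppose that for each sign the nodes $\alpha_i^\pm$ lie in distinct connected components of $I\cup\{\alpha_1^\pm,\dots,\alpha_k^\pm\}$. Suppose also that the component of $\alpha_i^\pm$ is a marked diagram of $\PP^{r_i-1}$, of type $A$ or $C$, with $r_i$ independent of the sign. Then the flag variety $F=G/P$ defined by the marked nodes is a \emph{multiple roof}.
\end{definition}

For $k=1$ these are the homogeneous roofs of \cite{Kan,Ram}. Put $L_i=\omega_{\alpha_i^+}+\omega_{\alpha_i^-}$. Let $p_\pm:F\to Z_\pm$ be the projection which unmarks all nodes of the given sign, and put $\Ec_i^\pm=p_{\pm*}L_i$. The \emph{local model} is
\begin{equation}\label{eq_model}
\wt X=\Tot_F\Big(\bigoplus L_i^\vee\Big)\longrightarrow X_\pm=\Tot_{Z_\pm}\Big(\bigoplus(\Ec_i^\pm)^\vee\Big)\longrightarrow X_0=\operatorname{Spec}H^0(\wt X,\Oc).
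\end{equation}
The first map blows up the union of the $k$ loci where one summand vanishes, and the second is a small resolution. Since $-K_F=\sum r_iL_i$, the canonical bundles of $X_\pm$ are trivial.

For $J\subset\{1,\dots,k\}$ let $F_J$ be a fiber of the projection of $F$ which unmarks the $\alpha_i^\pm$ with $i\in J$. The $F_J$ are the fibers of $\wt X\to X_0$, and $G\times\Gm^k$ acts transitively on the fibers with given $J$. The normal bundle of $F_J$ in $\wt X$ is the sum of $\bigoplus_{i\in J}L_i^\vee$ and a trivial bundle.

\subsection{Normal crossing $K$-equivalences}
\begin{definition}\label{def_keq}
A $K$-equivalence of smooth projective varieties is \emph{normal crossing} if it is resolved by blowups $g_\pm:\wt\Xc\to\Xc_\pm$ of transversal unions of $k$ smooth subvarieties, with the same exceptional divisors $E_1,\dots,E_k$.

It is \emph{homogeneous of type $F$} if $\bigcap E_i\neq\emptyset$ and there is a birational morphism $\wt\Xc\to\Xc_0$ to a normal proper algebraic space, factoring through $g_+$ and $g_-$, with the following property. Every reduced fiber is isomorphic to some $F_J$, in such a way that $\Oc(-E_i)$ restricts to $L_i$, the maps $g_\pm$ restrict to $p_\pm$, and the normal bundle is the sum of $\bigoplus_{i\in J}L_i^\vee$ and a trivial bundle.
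\end{definition}

\section{A flop with singular intermediate models}\label{sec_ex}

Color a Dynkin diagram with two colors so that adjacent nodes differ. If the colors occur equally often, any bijection between them makes $G/B$ a multiple roof. This applies to $E_6$, $E_8$ and $F_4$, for instance. We consider $G=SL(2k+1)$ with the pairs of nodes
\[
(\alpha_i^+,\alpha_i^-)=(2i+1,2i)\quad(i<k),\qquad(\alpha_k^+,\alpha_k^-)=(1,2k).
\]
Compactify $\wt X$ and $X_\pm$ to the fiber products of the projective completions of the $L_i^\vee$ and $(\Ec_i^\pm)^\vee$. This gives a homogeneous normal crossing $K$-equivalence $\Xc_+\dashrightarrow\Xc_-$ over a projective variety $\Xc_0$ of dimension $2k(k+1)$.

\begin{proposition}\label{prop_example}
The variety $\Xc_0$ has $2^k$ projective small $\QQ$-factorializations, and only $\Xc_+$ and $\Xc_-$ are smooth.
\end{proposition}
\begin{proof}
Choose one node from each pair and contract the corresponding $k$ extremal rays of $\wt\Xc$. The result is a small $\QQ$-factorialization whose relative nef cone is spanned by the weights of the other $k$ nodes. In the relative class group $\omega_{\alpha_i^+}=-\omega_{\alpha_i^-}$, so these cones are the $2^k$ orthants and there are no other models.

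Near its deepest stratum, a model is the product of an affine space with the multicones over the complete flag varieties of the connected components of the chosen set. It is therefore smooth only if no two chosen nodes are adjacent. Such a set has the form $\{1,3,\dots,2j-1,2j+2,\dots,2k\}$. For $0<j<k$ it contains both $1$ and $2k$, which belong to the same pair.
\end{proof}

\section{Mutations of periodic collections}\label{sec_mut}

\subsection{Markings}
Let $\Tc$ be a triangulated category with an autoequivalence $\la1\ra$. Assume that $\Hom^\bullet(E\la n\ra,E')$ is always finite dimensional, and vanishes for $n\gg0$.

A \emph{configuration} is a union $A\subset\CC$ of finitely many orbits of $2\pi\ii\ZZ$. The \emph{height} of a point is its imaginary part.

\begin{definition}
A \emph{marking} of a configuration $A$ with distinct heights is a family of exceptional objects $(E_u)_{u\in A}$, taken up to isomorphism and shift, which generates $\Tc$ and satisfies $E_{u+2\pi\ii}=E_u\la1\ra$ and $\Hom^\bullet(E_u,E_v)=0$ for $u$ higher than $v$.
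\end{definition}

Markings are \emph{transported} along paths of configurations. When two points exchange heights, the one on the right keeps its object and the other object is mutated through it. Mutations satisfy the braid relations, so markings form a covering space of the space of configurations. For a family of configurations in which points may collide, a \emph{system} is a section of this covering over the locus without collisions.

We say that an object \emph{has heights in} an interval if it is generated by the $E_u$ with $\im u$ in that interval.

\subsection{Preparatory lemmas}
The first lemma is an abstract form of the window construction of \cite{HL,BFK}.

\begin{lemma}\label{lem_glue}
Let $A=A'\sqcup A''$. A marking of $A$ is equivalent to the data of a $\la1\ra$-stable thick subcategory $\Kc$, a marking of $A'$ in $\Kc$ and a marking of $A''$ in $\Tc/\Kc$. This correspondence commutes with transport as long as $A'$ stays to the right of $A''$.
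\end{lemma}
\begin{proof}
Let $\Kc_{>h}$ and $\Kc_{<h}$ be generated by the objects of $A'$ above and below a general height $h$. A given object receives morphisms from only finitely many of the former, and maps to only finitely many of the latter. Hence finitely many mutations give
\[
\Tc=\la\Kc_{<h},\Gc_h,\Kc_{>h}\ra,\qquad \Gc_h\simeq\Tc/\Kc.
\]
For $h\geq h'$, morphisms from $\Gc_h$ to $\Gc_{h'}$ can be computed in $\Tc/\Kc$. We obtain the marking of $A$ by lifting the object at $u\in A''$ to $\Gc_{\im u}$. Conversely, in any marking of $A$ the object at $u$ lies in $\Gc_{\im u}$. When $u$ passes a point of $A'$, its lift is mutated and the other object is unchanged.
\end{proof}

\begin{lemma}\label{lem_speed}
Suppose that, along a path of duration one, all heights have derivative in $[v,v']$. An object with heights in $[h,h']$ at the start has heights in $[h+v,h'+v']$ at the end.
\end{lemma}
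\begin{proof}
A horizontal line moving with speed less than $v$ is crossed only upwards, so the subcategory generated by the objects above it can only grow. The upper bound is symmetric.
\end{proof}

\begin{lemma}\label{lem_hartogs}
Let $\Omega\subset\CC^n$ be the tube over a connected open subset of $\mathbb R^n$ whose convex hull is $\mathbb R^n$. A holomorphic family of configurations on $\Omega$, generically without collisions, extends to $\CC^n$. Every system on $\Omega$ extends uniquely to $\CC^n$.
\end{lemma}
\begin{proof}
By Bochner's tube theorem, $\CC^n$ is the envelope of holomorphy of $\Omega$. Hence the symmetric functions of the $e^{u}$ and of the $e^{-u}$ extend, and so does the family. Let $\Delta\subset\CC^n$ be the hypersurface of collisions. By a theorem of Grauert and Remmert \cite[\S3.4]{JP}, the envelope of $\Omega\setminus\Delta$ is $\CC^n\setminus\Delta$. By Kerner \cite{Ker}, the fundamental group of a domain surjects onto that of its envelope. So a section of a covering over $\Omega\setminus\Delta$ extends over $\CC^n\setminus\Delta$.
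\end{proof}

\section{The Toda lattice and mutations}\label{sec_toda}

\subsection{Setup and notation}
Let $\Gm$ act on $G/B$ through a regular cocharacter. At the fixed point $w$, a line bundle $\lambda$ has weight $\la\lambda,\sigma_w\ra$, where the $\sigma_w\in\mathfrak t$ form a regular $W$-orbit. Twist the action on each $L_i^\vee$ by a large integer $m$, so that all weights $m-\la L_i,\sigma_w\ra$ are positive. Write $2\rho=\sum c_\alpha\alpha$, and choose distinct primes $M_i$ larger than these weights and than $\sum c_\alpha$.

Over the gerbe of roots $N_i^{M_i}=L_i^\vee$ on $G/B$, define
\[
\Yc=\Tot\Big(\bigoplus N_i\Big)\subset Y=\prod_i\PP(\Oc\oplus N_i).
\]
The smooth stack $\Yc$ is proper over $\wt X$, with general fiber $P/B$. We take $\Tc=D^b_{\Gm}(Y)$, and $\la1\ra$ is the twist by the character of weight one. By the choice of the $M_i$, near a fixed point $[Y/\Gm]$ is the quotient of a vector space by a torus with character group $\Xi=(M_1\cdots M_k)^{-1}\ZZ$.

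We use coordinates $\bt=(t,T_1,\dots,T_k)$ on $\Pic(Y)\otimes\CC$, where $t=\sum t_\alpha\omega_\alpha$ and $T_i$ is the coefficient of the $i$-th divisor at infinity. The ample cone is the positive orthant. The relative anticanonical class $\gamma_i$ of the $i$-th $\PP^1$-bundle has $t=-L_i/M_i$ and $T_i=2$, the other $T_j$ being zero.

Let $\pi$ be a $\PP^1$-bundle structure on $G/B$ or $Y$, with relative anticanonical class $\gamma$. Write $\bt=\bar\bt+T\gamma/2$, with $\bar\bt$ an equivariant class on the base. At a fixed point $z$ of the base, let $\bar\bt_z$ be the weight of $\bar\bt$, and let $\pm\mu_z$ be the tangent weights of the fiber. A \emph{model configuration} for $\pi$ is
\begin{equation}\label{eq_modelconf}
\bigcup_z\big(\bar\bt_z+c_z+A_{\mu_z}(T)\big),
\end{equation}
where the $c_z$ are constants. The family $A_\mu(T)$ and its $\delta$-deformations are defined in Appendix \ref{app}.

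\subsection{The spectrum}
Identify the Cartan subalgebra of the Langlands dual Lie algebra with $\mathfrak t$ by an invariant form. Let $\chi$ be its tuple of basic invariant polynomials, and put
\[
\mathsf L(\sigma,q)=\sum f_\alpha+\sigma+\sum q_\alpha e_\alpha.
\]
Normalize the root vectors so that the root subgroup of $e_\alpha$ conjugates $f_\alpha+\sigma'$ to the elements $f_\alpha+\sigma+q_\alpha e_\alpha$ with
\begin{equation}\label{eq_sl2}
\sigma=\sigma'+s\alpha^\vee,\qquad q_\alpha=s(s+\la\alpha,\sigma'\ra).
\end{equation}
Each level set of $\chi\circ\mathsf L$ is finite and flat over the space of $q$. Over the locus $q_\alpha=e^{t_\alpha}$ it is smooth and $\la dt,\sigma\ra$ is closed on it, by the complete integrability of the Toda lattice \cite{Kos}. We use the level $\chi_0=\chi(\sigma_w)$. If $q_\beta=0$, then $\mathsf L$ lies in a parabolic subalgebra, and therefore
\begin{equation}\label{eq_classical}
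\la\omega_\beta,\sigma\ra\in\{\la\omega_\beta,\sigma_w\ra: w\in W\}.
\end{equation}
If several $q_\beta$ vanish, one $w$ serves for all of them. Put
\[
\epsilon_\alpha=\max_{\beta\neq\alpha}|q_\beta|(1+|q_\alpha|)^{-\la\alpha,\beta^\vee\ra/2}.
\]

\begin{lemma}\label{lem_toda}
Over the region where some $\epsilon_\alpha$ is small, $\la dt,\sigma\ra$ has a primitive $u^\circ$, defined modulo $2\pi\ii\ZZ$. For small $q$ its branches are
\begin{equation}\label{eq_constants}
u^\circ_w=\la t,\sigma_w\ra+\sum_\mu(2\mu-2\mu\log\mu-\pi\ii\mu)+O(|q|),
\end{equation}
where $\mu$ runs over the positive tangent weights at $w$. Where $\epsilon_\alpha$ is small, its values are within $O(\epsilon_\alpha)$ of a model configuration for the $\PP^1$-bundle defined by $\alpha$.
\end{lemma}
\begin{proof}
Use \eqref{eq_sl2} to remove the term $q_\alpha e_\alpha$. By homogeneity $|s|=O(1+|q_\alpha|^{1/2})$, so $\mathsf L$ becomes $\sum f_\beta+\sigma'+O(\epsilon_\alpha)$. Hence $\sigma'=\sigma_w+O(\epsilon_\alpha)$ for some $w$. By the implicit function theorem, $s$ and the $q_\beta$ with $\beta\ne\alpha$ are coordinates on the two sheets belonging to the fiber through $w$. They range over a contractible domain, if we include the loci $q_\beta=0$ and $q_\alpha=0$.

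By \eqref{eq_classical}, the closed form $\la dt,\sigma\ra$ has logarithmic poles with integral residues, so it has a primitive modulo $2\pi\ii\ZZ$. At $\epsilon_\alpha=0$ we have $\la\alpha,\sigma\ra^2=\la\alpha,\sigma_w\ra^2+4q_\alpha$, which is the derivative relation of the model. Integrating from this locus gives the error $O(\epsilon_\alpha)$.

The two fixed points of a fiber have the same tangent weights, except for $\pm\mu$. So the constants in \eqref{eq_constants} differ exactly as in Lemma \ref{lem_P1}(a), and the primitives for different $\alpha$ can all be normalized by \eqref{eq_constants}. They then agree on the overlaps, where every $q_\beta$ is small.
\end{proof}

Let $A(\bt)$ be the set of critical values, in $x\in\CC^k$, of
\begin{equation}\label{eq_potential}
u^\circ\Big(t+\sum x_iL_i/M_i\Big)+\sum\big(e^{x_i}+e^{T_i-x_i}-mx_i/M_i\big).
\end{equation}
Put $y_i=e^{x_i/M_i}$ and $\tau_i=e^{T_i-x_i}$. Let $\tilde q_\alpha=q_\alpha y_i$ for $\alpha=\alpha_i^\pm$, and $\tilde q_\alpha=q_\alpha$ for $\alpha\in I$. The critical points are the solutions of
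\begin{equation}\label{eq_spectrum}
\chi(\mathsf L(\sigma,\tilde q))=\chi_0,\qquad M_i(y_i^{M_i}-\tau_i)=m-\la L_i,\sigma\ra,\qquad y_i^{M_i}\tau_i=e^{T_i},
\end{equation}
and the critical values satisfy
\begin{equation}\label{eq_du}
du=\la dt,\sigma\ra+\sum\tau_i\,dT_i.
\end{equation}
Give degree one to $\sigma,\sigma_w,m,\tau_i$, degree $1/M_i$ to $y_i$, degree two to $e^{T_i}$, and degree $\la\kappa,\alpha^\vee\ra>0$ to $q_\alpha$, where $\kappa=2\rho-\sum L_i/M_i$. Then \eqref{eq_spectrum} is homogeneous, and has only the zero solution when all parameters vanish. So its solution scheme is finite and flat over the space of $(q,e^T)$.

\subsection{Construction of the system}
\begin{proposition}\label{prop_system}
The family $A(\bt)$ extends to all $\bt$, satisfies \eqref{eq_du}, and carries a system in $\Tc$. For a weight $\lambda$, the marking at $\bt+2\pi\ii\lambda$ is the marking at $\bt$ tensored with $\lambda^\vee$.
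\end{proposition}
\begin{proof}
\emph{Step 1: large volume.} Let $\Omega_0$ be the tube where all coordinates have sufficiently negative real part. There the points of $A(\bt)$ are close to $\bt_p+c_p+2\pi\ii\xi$, where $p$ is a fixed point of $Y$ and $\xi\in\Xi$. We normalize $c_p$ by \eqref{eq_constants}, and by Lemma \ref{lem_P1}(a) applied to each variable $x_i-T_i/2$.

Let $S_p$ be the attracting cell of $p$. Filter $\Tc$ by supports in closed unions of cells. The subquotient belonging to $p$ is generated by the $\Oc_{S_p}\la\xi\ra$. These form an exceptional collection, because the coordinates on $S_p$ and its normal directions have negative weights. Place $\Oc_{S_p}\la\xi\ra$ at the point $(p,\xi)$ and glue by Lemma \ref{lem_glue}.

Cells in the boundary of $S_p$ lie to the right of $p$, and incomparable cells are orthogonal in the relevant subquotient. So this is a system on $\Omega_0$. It has the stated behavior under $2\pi\ii\lambda$.

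\emph{Step 2: one $\PP^1$-bundle.} Let $\pi:Y\to V$ be the bundle defined by a root $\alpha\in I$, with $\gamma=\alpha$, or the $i$-th bundle, with $\gamma=\gamma_i$. Take a ray in the direction $\gamma$ starting in $\Omega_0$. First fix its initial value of $\re T$, and then take $-\re\bar\bt$ general and sufficiently ample.

On a thin tube around the ray, $A(\bt)$ is, over each $z$, a $\delta$-deformation of \eqref{eq_modelconf}, with $\delta$ as small as we wish. Indeed, the error terms of Lemma \ref{lem_toda} and the remaining $e^{T_j}$ stay uniformly small, and we let them tend to zero. Simple ramification of the solution scheme persists in this deformation. If $\phi$ is a local equation of the branch locus, then by \eqref{eq_du} the two values which meet there differ by a unit times $\phi^{3/2}$.

Near a fixed point $z\in V$ the bundle is equivariantly trivial. Let $(E_u)$ be the marking of the fiber given by Lemma \ref{lem_P1}. Then the objects $\Oc_{S_z}\boxtimes E_u$ mark the subquotient of $\Tc$ supported over $S_z$. Here we use that $E_u\la\xi\ra$ has heights above $u$ for $\xi>0$, which holds for small $\delta$ by Lemma \ref{lem_speed}. Glue these markings in the order of the numbers $\re\bar\bt_z$.

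Suppose that $\re T$ is large and $T\in\Theta_j=\{|\im T-2\pi j|<3\pi/2\}$. Let $H_j$ be the half of the configuration described in Lemma \ref{lem_P1}(b). We claim that the glued object at $u\in H_j$ is
\begin{equation}\label{eq_pullback}
\pi^*E\otimes\Oc_\pi(-j),
\end{equation}
where $E$ is glued from the cells of $V$ using the heights of $H_j$ alone. Indeed, the glued object is characterized by its orthogonality to the higher and lower objects over each deeper cell. By the K\"unneth formula, for \eqref{eq_pullback} this follows from the same property of $E$, because the linearizations of $\Oc(-j)$ belong to the marking of each fiber.

We now check the transport rule. By Lemma \ref{lem_glue} it holds for two points over the same $z$, and whenever the right point lies over the deeper cell. The numbers $\re\bar\bt_z$ are far apart. So in the remaining case $\re T$ is large, the right point lies in $H_j$ with $T\in\Theta_j$, and the left point does not lie in $H_j$. By \eqref{eq_pullback} the right point keeps its object, as required. Thus the system of Step 1 continues along the ray.

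\emph{Step 3: a marked root.} Let $\alpha=\alpha_i^\pm$, and let $Y'$ be defined like $Y$ but omitting the index $i$. Then $\alpha$ defines a $\PP^1$-bundle on $Y'$, to which Step 2 applies. If $\pi:Y\to V$ is the $i$-th bundle, $D^b_{\Gm}(V)$ is the orthogonal sum of $M_i$ twists of $D^b_{\Gm}(Y')$.

Follow a $\gamma_i$-ray on which $\re\bar\bt$ is a starting point of Step 2 for $(Y',\alpha)$. When the real part of $T=T_i$ is very large, turn in the direction $\alpha+2\gamma_i$. On this second leg $(1+|\sigma|)^2|e^{-T/2}|$ stays as small as we wish. Solving \eqref{eq_spectrum} gives
\[
x_i=T/2+\pi\ii n+O\big((1+|\sigma|)|e^{-T/2}|\big),\qquad n\in\ZZ/2M_i.
\]
So the points with given $n$ form a $\delta$-deformation of the model for $Y'$ at $t+(T/2+\pi\ii n)L_i/M_i$, translated by
\[
(-1)^n2e^{T/2}-m(T/2+\pi\ii n)/M_i.
\]
The half $H_j$ consists of the points with $n\equiv j\bmod2$.

Put $\Bc_j=\pi^*D^b_{\Gm}(V)\otimes\Oc_\pi(-j)$. At the corner, for $T\in\Theta_j$, Equation \eqref{eq_pullback} shows that $H_j$ carries the large volume markings of the $M_i$ summands of $\Bc_j$. By Steps 1 and 2 for $Y'$, this marking of $H_j$ in $\Bc_j$ continues along the second leg, for all values of $\im T$. It remains to combine the two halves.

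On $\Theta_j\cap\Theta_{j+1}$ take the union of the markings in $\Tc=\la\Bc_{j+1},\Bc_j\ra$. It is a marking at the corner. By \eqref{eq_du}, along the leg all points of $H_j$ rise and all points of $H_{j+1}$ sink. By Lemma \ref{lem_speed}, applied in $\Bc_j$ and $\Bc_{j+1}$, the union remains a marking, and objects of different halves are orthogonal when their heights cross. So it is a system.

For $|\im T-2\pi j|<3\pi/4$ the half $H_j$ lies to the right of the other half, and we use Lemma \ref{lem_glue} with $\Kc=\Bc_j$. The systems on $\Tc/\Bc_j$ induced from $\Bc_{j-1}$ and $\Bc_{j+1}$ agree at the corner, hence everywhere. These prescriptions match, and give a system along the second leg.

\emph{Step 4: continuation.} Choose the rays and broken rays to be disjoint outside $\Omega_0$, and let $\Omega$ be the union of $\Omega_0$ and their tubes. The recession cone of the convex hull of its base contains the negative orthant, the roots $\alpha\in I$, and the vectors $\alpha_i^\pm+2\gamma_i$. It therefore contains
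\[
2\rho+2\sum_i(c_{\alpha_i^+}+c_{\alpha_i^-})\gamma_i.
\]
All coordinates of this vector are positive, by the choice of the $M_i$. So the convex hull is the whole space and Lemma \ref{lem_hartogs} applies. The remaining assertions follow by uniqueness of continuation.
\end{proof}

Now let all $\re T_i$ tend to $-\infty$, with $t$ in a compact set. If some $\tau_i$ has a nonzero limit, then $y_i\to0$, and by \eqref{eq_classical} the limit of $\tau_i$ is negative. By \eqref{eq_du} such points escape to the right, while the others converge. The subcategory generated by the escaping points is independent of $t$, and by Step 1 it consists of the objects supported on $Y\setminus\Yc$. Passing to the quotient, we obtain the following.

\begin{corollary}\label{cor_open}
There is a system in $D^b_{\Gm}(\Yc)$ over all $t\in\mathfrak t^*$, with the same behavior under $2\pi\ii\lambda$. Its points satisfy $du=\la dt,\sigma\ra$ and correspond to the solutions of
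\begin{equation}\label{eq_open}
\chi(\mathsf L(\sigma,\tilde q))=\chi_0,\qquad M_iy_i^{M_i}=m-\la L_i,\sigma\ra.
\end{equation}
\end{corollary}

Let $\TT$ be the maximal torus of $G\times\Gm^k$. All objects of this system are $\TT$-linearizable, since gluing and mutation preserve that property.

\section{Derived equivalence of the local models}\label{sec_local}

\subsection{Semiorthogonal decompositions}
Let $\Sigma(q)$ be the set of values of $\la\kappa,\sigma\ra$ on the solutions of \eqref{eq_open} with $\chi_0=0$ and $m=0$. We also write $\Sigma(t)$ when $q=e^t$. By homogeneity, at the parameter $t+\kappa\log\zeta$ the derivatives $du/d\zeta$ tend to the elements of $\Sigma(t)$ as $\zeta\to\infty$.

For $c\notin\re\Sigma(t)$ and $R\gg0$, let $\Fc_c(t)$ be generated by the objects at $t+\kappa\log R$ whose points satisfy $\re u>cR$. By Lemma \ref{lem_glue} it is independent of $R$ and locally constant in $(t,c)$. Call $t$ \emph{regular} if $\Sigma(t)$ has the maximal number of elements, and \emph{general} if moreover their real parts are distinct.

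\begin{proposition}\label{prop_sod}
For general $t$, the filtration $\Fc_c(t)$ induces a semiorthogonal decomposition of $D^b(\Yc)$, invariant under $G\times\Gm^k$. The components for any two general points are matched by $X_0$-linear equivalences composed of inclusions and projections.
\end{proposition}
\begin{proof}
Let $t$ be regular and put $\zeta=Re^{\ii\varphi}$. Suppose several elements of $\Sigma(t)$ have the same real part, and let $\Qc$ be the corresponding subquotient. Divide them into an upper and a lower group by a height $h$, at distance more than $4\eta$ from each. For small $\epsilon$, the upper group is on the right at $\varphi=-\epsilon$ and generates a subcategory $\Kc\subset\Qc$. The lower group is on the right at $\varphi=\epsilon$ and generates $\Kc'\subset\Qc$. We claim that
\begin{equation}\label{eq_wall}
\Qc=\la\Kc',\Kc\ra.
\end{equation}

Take $\epsilon$ so small that rotating from $-\epsilon$ to $\epsilon$ changes heights by less than $\eta R$. Apply Lemma \ref{lem_speed} along the rays $\varphi=\pm\epsilon$. For $R\gg0$, a fixed object of $\Kc$ at $-\epsilon$, or of $\Qc/\Kc'$ at $\epsilon$, has heights above $(h+2\eta)R$. A fixed object of $\Kc'$ at $\epsilon$, or of $\Qc/\Kc$ at $-\epsilon$, has heights below $(h-2\eta)R$. In particular $\Hom^\bullet(\Kc,\Kc')=0$.

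Given $E\in\Qc$, cut it at height $hR$ and angle $-\epsilon$, obtaining a triangle $E^>\to E\to E^<$. The image of $E^>$ in $\Qc/\Kc$ vanishes, so $E^>\in\Kc$. At angle $\epsilon$ the object $E^<$ has heights below $(h+\eta)R$, so the map $E\to E^<$ vanishes in $\Qc/\Kc'$. There $E$ is thus a summand of $E^>$. The category $\Kc$ is idempotent complete and embeds in $\Qc/\Kc'$, which proves \eqref{eq_wall}.

It follows that $\Qc$ has a semiorthogonal decomposition whose two filtrations are those at $\pm\epsilon$. So the subquotients on the two sides are equivalent. The regular locus is connected, and every tie can be crossed by such a rotation. Hence the subquotients at any two general points are equivalent.

To prove admissibility, rotate a general $t$ through the angle $\pi$. Every pair of elements is exchanged once, and the one initially on the right passes above. Let $\Kc$ be the smallest nonzero term of the initial filtration. By \eqref{eq_wall} and induction on the exchanges, the term ending with the element belonging to $\Kc$ is always $\la\Fc,\Kc\ra$, where $\Fc$ is the preceding term. At the end this term is the whole category, so $\Kc$ is right admissible. The induced filtrations of the quotient by $\Kc$ again satisfy \eqref{eq_wall}, and we conclude by induction on the number of elements. The resulting decomposition is $\la1\ra$-stable, so it induces one of $D^b(\Yc)$. It is $X_0$-linear because $X_0$ is affine.

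The decomposition is $\TT$-invariant, and for $G$ we argue as in \cite{KO}. Let $E,E'$ be $\TT$-equivariant generators of a term and of its right orthogonal. The complexes $R\Hom(g^*E,E')$ form a bounded coherent complex on $G\times X_0$. Its support is conical and misses $\{1\}\times X_0$, so it misses $U\times X_0$ for a neighborhood $U$ of $1$. Since $U$ generates $G$, the term is invariant.
\end{proof}

Restricting to a general fiber over $X_0$ decomposes the nonzero free group $K_0(P/B)$. The \emph{rank} of a component is the rank of its summand. The equivalences of Proposition \ref{prop_sod} preserve ranks.

\subsection{Recognizing $X_+$}
Put $\ell=\sum\omega_{\alpha_i^-}$, which is ample on $Z_+$, and let $\ell_0$ be its largest weight at a fixed point. Its section $\theta$ of weight $\ell_0$ is nonzero exactly on the open cell $\Af\subset X_+$, an affine space with positive weights. Let $q^0$ be general subject to $q^0_{\alpha_i^-}=0$ for all $i$.

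\begin{lemma}\label{lem_simple}
Rescale $q^0$ by $R\to\infty$. On the solutions of \eqref{eq_open} with $\la\ell,\sigma\ra=\ell_0$, counted with multiplicity, the numbers $\la\kappa,\sigma\ra/R$ have pairwise distinct limits.
\end{lemma}
\begin{proof}
These are the solutions of \eqref{eq_open} for the Levi subgroup with nodes $I\cup\{\alpha_1^+,\dots,\alpha_k^+\}$. The limit scheme, with $\chi_0=m=0$, is a product over its simple factors, each of which has at most one marked node $\alpha$.

We first show that this scheme is reduced. For unmarked factors, and at points with $y\ne0$, this follows from the smoothness of the Toda level set and generic smoothness. Consider a point with $y=0$. The equation $My^M=-\la\omega_\alpha,\sigma\ra$ makes $\la\omega_\alpha,\sigma\ra$ vanish to first order.

The dual Lie algebra is $\mathfrak{sl}_r$ or $\mathfrak{so}_{r+1}$, and $\mathsf L$ is tridiagonal in its standard representation. Let $\mathsf L'$ be the block belonging to the unmarked nodes. It is nilpotent at our point. Consider the constant, respectively the linear, coefficient of the characteristic polynomial of $\mathsf L$. To first order it is a nonzero multiple of $q_\alpha yD$, where $D$ is the minor of $\mathsf L'$ omitting its first row and column. Two consecutive minors of this kind cannot both vanish when the off-diagonal entries are nonzero, so $D\ne0$. Thus $y$ vanishes to first order. The remaining equations are the Toda equations of $\mathsf L'$, whose general fiber is reduced.

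On each branch, $e=\la\kappa,\sigma\ra$ satisfies $de=\la dt,\sigma\ra$. Two branches with the same $e$ therefore have the same $\sigma$. The quadratic invariant of each factor then shows that they have the same $y$.
\end{proof}

We may assume that the elements of $\Sigma(q^0)$ have distinct real parts. For general $t$ with $e^t$ near $q^0$, group the components of Proposition \ref{prop_sod} according to the nearest element of $\Sigma(q^0)$. We call the groups \emph{coarse components}. The coarse filtration is unchanged along the path from $t$ to $t+2\pi\ii\ell$. It is therefore stable under tensoring with $\ell^{\pm1}$, and the coarse components are $X_+$-linear.

\begin{proposition}\label{prop_identify}
A coarse component $\Dc$ of positive rank is $X_+$-linearly equivalent to $D^b(X_+)$.
\end{proposition}
\begin{proof}
\emph{Step 1: a single generator over $\Af$.} We work $\Gm$-equivariantly. Move from $t+\kappa\log R$ in the direction $-\ell$ for a time $s\le\epsilon R$, and put $\delta=\max_i|q_{\alpha_i^-}|$ with $q=e^t$. By \eqref{eq_classical}, homogeneity and the Nullstellensatz, $\la\ell,\sigma\ra$ is within $O(R(\delta e^{-s})^\eta)$ of a weight $\ell_p$ of $\ell$, for some $\eta>0$. So at $s=\epsilon R$ the numbers $\re u/R$ are arbitrarily close to
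\[
\re e-\epsilon\ell_p,\qquad e\in\Sigma(q^0),
\]
if $\delta$ is small and $R$ is large. For small $\epsilon$ the coarse filtration does not change on the way.

Let $\Dc'\subset\Dc$ be generated by the points with $\ell_p<\ell_0$. By Lemma \ref{lem_simple} at most one further orbit of points belongs to $\Dc$, and it lies to their left. Along the path $2\pi\ii\ell$ the heights rise by approximately $2\pi\ell_p$. Hence $\Dc'$ is stable under $\ell^{\pm1}$. By Lemma \ref{lem_speed}, for $E'\in\Dc'$ the map
\[
\theta^n:E'\la n\ell_0\ra\longrightarrow E'\otimes\ell^n
\]
goes from higher to lower heights when $n\gg0$, so it vanishes. Thus $\Dc'$ restricts to zero over $\Af$.

Since $\Dc$ has positive rank, the further orbit exists. Let $E$ be its object. In $\Dc/\Dc'$ the objects $E\la\ell_0\ra$ and $E\otimes\ell$ agree up to shift, so $\theta$ is either zero or invertible on $E$. It is not zero, because $\Dc|_\Af\neq0$. Hence $\Dc|_\Af=\Dc/\Dc'$. This category is generated by the twists of $E$, and the weight-graded dg algebra $\Lambda=R\Hom(E|_\Af,E|_\Af)$ has weights $\le0$, with $\Lambda_0=\CC$.

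\emph{Step 2: $\Lambda=\CC[\Af]$.} Put $\bar\Lambda=\Lambda\otimes_{\CC[\Af]}\CC$, which is finite dimensional by properness. The algebra $\Lambda$ is homologically smooth, since it describes a semiorthogonal component of a smooth separated Deligne--Mumford stack \cite{BLS}. Hence $C=\CC\otimes_\Lambda\CC$ is finite dimensional too.

Filtering $\bar\Lambda$ by weights filters
\[
\bar\Lambda\otimes_\Lambda\CC=\CC\otimes_{\CC[\Af]}\CC=\textstyle\bigwedge^\bullet T_0^\vee\Af
\]
with associated graded $\bar\Lambda\otimes C$. The lowest weight space of the exterior algebra is a line, so the same holds for $\bar\Lambda$. Moreover the $\TT$-character of $\bar\Lambda$ divides $\prod(1-e^{-b})$, where $b$ runs over the weights of $\Af$. Each $b$ is a root or has degree one for a factor of $\Gm^k$, so it is primitive or twice a primitive character. Every irreducible factor of the product therefore takes the value $0$ or $\pm2$ at the identity.

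The value of the character of $\bar\Lambda$ at the identity is the Euler pairing of $E$ with itself on a general fiber $P/B$. The group $K_0(P/B)$ is generated by line bundles, which extend equivariantly to $\Yc$. So its nonzero summand belonging to $\Dc$ is generated by the class of $E$. The Euler form is unimodular, hence the value is $\pm1$.

The character of $\bar\Lambda$ is therefore a monomial. Its weight zero space and its lowest weight space are both lines, so they coincide. Thus $\bar\Lambda=\CC$, and $\Lambda=\CC[\Af]$ by Nakayama's lemma.

\emph{Step 3: gluing.} The $G$-translates of $\Af$ cover $X_+$, and $\Dc$ is $G$-invariant. So $\Dc$ is Zariski locally generated by a relatively exceptional object, unique up to shift and twist. The Zariski groups $H^1(X_+,\ZZ)$ and $H^2(X_+,\Oc^*)$ vanish. Hence these objects glue to one object $E$, and $\Dc=E\otimes D^b(X_+)$.
\end{proof}

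\begin{theorem}\label{thm_local}
For every multiple roof there is an $X_0$-linear equivalence $\Phi:D^b(X_+)\to D^b(X_-)$. It is the identity away from the exceptional loci, and its isomorphism class is invariant under $G\times\Gm^k$.
\end{theorem}
\begin{proof}
The varieties $X_\pm$ are connected, proper over $X_0$, and have trivial canonical bundle. By Serre duality over $X_0$, their derived categories have no nontrivial semiorthogonal decomposition.

Choose a general $t_+$ as above and a coarse component of positive rank. It is equivalent to $D^b(X_+)$, so it is a single component of Proposition \ref{prop_sod}. Choose $t_-$ in the same way with the signs exchanged. Our component is equivalent to a component of positive rank at $t_-$. The coarse component containing the latter is equivalent to $D^b(X_-)$, which is indecomposable, so the two coincide. This gives $\Phi$.

All the decompositions used are invariant under the connected group $G\times\Gm^k$. So are the relatively exceptional objects, since $\Pic X_\pm$ is discrete. Away from the exceptional loci, $\Phi$ is a twist by a shifted line bundle, by linearity. This line bundle extends to $X_-$, and we cancel it.
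\end{proof}

\section{Normal crossing $K$-equivalence and multiple roofs}\label{sec_global}

Fix a homogeneous normal crossing $K$-equivalence of type $F$, and put $b=\dim\Xc_0-\dim X_0\geq0$.

\begin{lemma}\label{lem_charts}
\'Etale locally on $\Xc_0$, the diagram $\wt\Xc\to\Xc_\pm\to\Xc_0$ is isomorphic to the product of \eqref{eq_model} with $\Af^b$, compatibly with the divisor classes $E_i$ on the fibers.
\end{lemma}
\begin{proof}
Let $N$ be the normal bundle of a fiber $F_J$. The obstructions to identifying its formal neighborhood with that of the zero section of $N$ lie in $H^1(T_{F_J}\otimes\Sym^jN^\vee)$ and $H^1(N\otimes\Sym^{j+1}N^\vee)$ for $j\ge1$ \cite{ABT}. The first groups vanish by the Kawamata--Viehweg theorem applied to nef line bundles on $T^\vee F_J$. The second vanish by Bott's theorem, because each summand is either dominant or has a coefficient equal to $-1$.

So the formal neighborhoods of $F_J$ in $\wt\Xc$ and in $\wt X\times\Af^b$ are isomorphic. The theorem on formal functions and Artin approximation \cite{Art1} give an \'etale local isomorphism. The maps to $\Xc_\pm$ are determined by the curves they contract.
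\end{proof}

\begin{theorem}\label{thm_global}(Theorem \ref{thm_main})
There is an $\Xc_0$-linear equivalence $D^b(\Xc_+)\simeq D^b(\Xc_-)$ which is the identity away from the exceptional loci.
\end{theorem}
\begin{proof}
Over the \'etale open sets of $\Xc_0$, consider linear equivalences together with an isomorphism to the identity away from the exceptional loci. Their kernels have no negative self-extensions, and the trivialization excludes automorphisms. By descent for linear dg categories \cite{Toe}, they form a sheaf of sets. Each chart of Lemma \ref{lem_charts} gives a local section by base change of $\Phi$. We must show that two such sections $\Phi_1,\Phi_2$ agree near any point $v$ of their common domain.

It suffices to show that $\Phi_1^{-1}\Phi_2$ sends the skyscraper sheaves over $v$ to skyscraper sheaves. Indeed, near that fiber its kernel is then a line bundle on a graph. This kernel is the structure sheaf of the diagonal outside codimension two, hence everywhere.

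This condition depends only on the formal charts. By the invariance in Theorem \ref{thm_local}, we may assume that both charts send $v$ to the same point of $X_0\times\Af^b$. They then differ by an element of the group $\Gamma$ of automorphisms of the formal neighborhood of $F_J$ which act trivially on $\Pic F_J$.

The proalgebraic group $\Gamma$ is connected. To see this, note that a diagram automorphism of $F_J$ fixing every marked node also fixes the chains of unmarked nodes attached to them. So the automorphisms of $F_J$ acting trivially on its Picard group form a connected group \cite{Dem}, and they lift to $\Gamma$. The automorphism group of the bundle $N$ is connected and also lifts. The remaining kernel is prounipotent.

As $x$ runs over the proper fiber of $X_+\times\Af^b$ over our point, the objects $\Phi(\Oc_x)$ are pushed forward from one infinitesimal neighborhood of the fiber on the other side. Hence $\Gamma$ acts on them through a connected algebraic quotient. In that quotient, consider the set of $g$ such that $\Phi^{-1}g^*\Phi(\Oc_x)$ is a skyscraper sheaf for every $x$. It is open, contains the identity and is closed under multiplication, so it is the whole group.

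Thus the local sections agree and glue to a global equivalence.
\end{proof}

\begin{corollary}\label{cor_simple}(Theorem \ref{thm_simple})
Every simple $K$-equivalence satisfies the $DK$-conjecture.
\end{corollary}
\begin{proof}
We may assume that the map is not an isomorphism. By \cite[Theorems A and B]{RZ}, the exceptional divisor is an \'etale locally trivial family $\pi:E\to S$ of roofs over a smooth projective base. Its fiber $F$ is homogeneous or of type $G_2^\dagger$. In the second case $\dim\Xc_\pm-\dim S=8$, and \cite[Theorem D]{RZ} gives the equivalence whenever this difference is at most $15$.

In the first case $F$ is a multiple roof with $k=1$, and $\Oc(-E)$ restricts to $L_1$. This bundle is relatively ample and its powers have no higher direct images. So by \cite[\S6]{Art2}, $\pi$ extends to a contraction $\wt\Xc\to\Xc_0$ of algebraic spaces, which factors through $g_\pm$. The normal bundle of a fiber is an extension of $L_1^\vee$ by a trivial bundle, and it splits because $H^1(F,L_1)=0$. Hence Theorem \ref{thm_global} applies.
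\end{proof}

\appendix
\section{Mutations on the projective line}\label{app}

Let a torus with character group $\Xi$ act on $\PP^1$, with tangent weights $\mu>0$ at $0$ and $-\mu$ at $\infty$. Let $A_\mu(T)$ be the set of critical values of $2e^{T/2}\cosh v-\mu v$, translated by $2\pi\ii\Xi$.

A \emph{$\delta$-deformation} of this family is a $2\pi\ii\ZZ$-periodic family, possibly depending on further parameters, which is joined to it by a homotopy moving points by less than $\delta$. We require that, locally during the homotopy, a ramified pair keeps the form $c\pm\phi^{3/2}$ with $c$ and $\phi$ continuous, and every other point is a continuous function.

\begin{lemma}\label{lem_P1}
The family $A_\mu(T)$ carries a system in the equivariant derived category of $\PP^1$ with the following properties.
\begin{enumerate}
\item[(a)] For $\re T\ll0$ it is glued from $\Oc_\infty\la\xi\ra$ at $u_\infty+2\pi\ii\xi$ and $\Oc_{\Af^1}\la\xi\ra$ at $u_0+2\pi\ii\xi$, where
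\[
u_0=\pi\ii\mu-u_\infty=\mu T/2+\mu-\mu\log\mu+o(1).
\]
\item[(b)] For $\re T\gg0$, let $H_j$ consist of the points coming from $v$ near $\pi\ii n$ with $n\equiv j\bmod 2$. If $|\im T-2\pi j|<3\pi/2$, they carry the linearizations of $\Oc(-j)$. For $j=0$, the critical value at $v$ near $0$ carries $\Oc$.
\end{enumerate}
For small $\delta$ the system persists on every $\delta$-deformation, with the same objects in (a) and (b).
\end{lemma}
\begin{proof}
The category is an orthogonal sum indexed by $\Xi/\mu\ZZ$. After rescaling, it suffices to construct the system for $\mu=1$ and $\Xi=\ZZ$. Put $z=2e^{T/2}$ and
\[
\eta=\sqrt{1+z^2}+\log\frac{z}{1+\sqrt{1+z^2}}.
\]
The configuration consists of the orbits of $\eta$ and $\pi\ii-\eta$. The function $\eta$ maps the strip $|\im T|<\pi$ conformally onto $\{\re\eta>0\}\cup\{|\im\eta|<\pi/2\}$ \cite[Chapter 10]{Olv}. So no collisions occur in this strip.

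Let $\Oc(a,b)$ be the line bundle with weights $a$ at $0$ and $b$ at $\infty$. For $|\im\eta|<\pi/2$, place $\Oc$ at $\eta$ and $\Oc_\infty$ at $\pi\ii-\eta$. In the half plane $\re\eta>0$ transport keeps $\Oc$. It replaces $\Oc_\infty$ by $\Oc(0,1)$ when $\im\eta$ passes $\pi/2$, and by $\Oc(1,0)$ when $\im\eta$ passes $-\pi/2$. All further exchanges involve orthogonal objects.

Pass from $T$ to $T+2\pi\ii$ by translating the points by $\pi\ii$ and tensoring the objects with $\Oc(0,1)$. The markings just listed agree along the common boundary of two strips. For $|z|<1$ both are glued as in (a). For $|z|>1$ both place $\Oc$ at $\eta$ and $\Oc(0,1)$ at $\pi\ii-\eta$. This gives a system satisfying (a) and (b).

Collisions occur only on these boundaries, in pairs within each orthogonal summand, and they are uniformly separated. For $|z|>1$ the colliding objects are orthogonal, so any small motion of the two points is allowed. For $|z|=1$ the pair is ramified, and the objects have a one-dimensional $\Hom^\bullet$. A loop of $\phi$ around zero then acts by three mutations, which fix the pair up to shift. This proves the last assertion.
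\end{proof}

\begin{thebibliography}{DHKR}
\bibitem[ABT]{ABT} M. Abate, F. Bracci, F. Tovena, \emph{Embeddings of submanifolds and normal bundles}, Adv. Math. 220 (2009).
\bibitem[Ar1]{Art1} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).
\bibitem[Ar2]{Art2} M. Artin, \emph{Algebraization of formal moduli II}, Ann. of Math. 91 (1970).
\bibitem[BFK]{BFK} M. Ballard, D. Favero, L. Katzarkov, \emph{Variation of geometric invariant theory quotients and derived categories}, J. Reine Angew. Math. 746 (2019).
\bibitem[BLS]{BLS} D. Bergh, V. Lunts, O. Schn\"urer, \emph{Geometricity for derived categories of algebraic stacks}, Selecta Math. 22 (2016).
\bibitem[BO]{BO} A. Bondal, D. Orlov, \emph{Derived categories of coherent sheaves}, Proc. ICM 2002, Vol. II.
\bibitem[Dem]{Dem} M. Demazure, \emph{Automorphismes et d\'eformations des vari\'et\'es de Borel}, Invent. Math. 39 (1977).
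\bibitem[DHKR]{DHKR} W. Donovan, W. Hara, M. Kapustka, M. Rampazzo, \emph{Window categories for a simple $9$-fold flop of Grassmannian type}, arXiv:2510.06184.
\bibitem[Dub]{Dub} B. Dubrovin, \emph{Geometry and analytic theory of Frobenius manifolds}, Proc. ICM 1998, Vol. II.
\bibitem[HL1]{HL} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).
\bibitem[HL2]{HL2} D. Halpern-Leistner, \emph{The noncommutative minimal model program}, arXiv:2301.13168.
\bibitem[Har]{Har} W. Hara, \emph{Derived equivalence for the simple flop of type $G_2^\dagger$ via tilting bundles}, arXiv:2412.14314.
\bibitem[JP]{JP} M. Jarnicki, P. Pflug, \emph{Extension of holomorphic functions}, de Gruyter, 2000.
\bibitem[Kan]{Kan} A. Kanemitsu, \emph{Mukai pairs and simple $K$-equivalence}, arXiv:1812.05392.
\bibitem[Kaw]{Kaw} Y. Kawamata, \emph{$D$-equivalence and $K$-equivalence}, J. Differential Geom. 61 (2002).
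\bibitem[KO]{KO} K. Kawatani, S. Okawa, \emph{Nonexistence of semiorthogonal decompositions and sections of the canonical bundle}, arXiv:1508.00564.
\bibitem[Ker]{Ker} H. Kerner, \emph{\"Uberlagerungen und Holomorphieh\"ullen}, Math. Ann. 144 (1961).
\bibitem[Kim]{Kim} B. Kim, \emph{Quantum cohomology of flag manifolds $G/B$ and quantum Toda lattices}, Ann. of Math. 149 (1999).
\bibitem[Kos]{Kos} B. Kostant, \emph{The solution to a generalized Toda lattice and representation theory}, Adv. Math. 34 (1979).
\bibitem[KS]{KS} A. Kuznetsov, M. Smirnov, \emph{Residual categories for (co)adjoint Grassmannians in classical types}, Compos. Math. 157 (2021).
\bibitem[Mor]{Mor} H. Morimura, \emph{Derived equivalences for the flops of type $C_2$ and $A_4^G$ via mutation of semiorthogonal decomposition}, arXiv:1812.06413.
\bibitem[Nam]{Nam} Y. Namikawa, \emph{Mukai flops and derived categories}, arXiv:math/0203287.
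\bibitem[Olv]{Olv} F. W. J. Olver, \emph{Asymptotics and special functions}, Academic Press, 1974.
\bibitem[Ram]{Ram} M. Rampazzo, \emph{Calabi--Yau fibrations, simple $K$-equivalence and mutations}, arXiv:2006.06330.
\bibitem[RX]{RX} M. Rampazzo, Y. Xie, \emph{Derived equivalence for the simple flop of type $D_5$}, arXiv:2410.20446.
\bibitem[RZ]{RZ} M. Rampazzo, N. Zhang, \emph{A classification of simple $K$-equivalences by roof type}, arXiv:2612.40882.
\bibitem[Seg]{Seg} E. Segal, \emph{A new 5-fold flop and derived equivalence}, Bull. Lond. Math. Soc. 48 (2016).
\bibitem[To\"e]{Toe} B. To\"en, \emph{Derived Azumaya algebras and generators for twisted derived categories}, Invent. Math. 189 (2012).
\bibitem[Ued]{Ued} K. Ueda, \emph{$G_2$-Grassmannians and derived equivalences}, Manuscripta Math. 159 (2019).
\bibitem[Xie]{Xie} Y. Xie, \emph{Derived equivalences of generalized Grassmannian flops: $D_4$ and $G_2^\dagger$ cases}, arXiv:2412.17130.
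\end{thebibliography}
\end{document}
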